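\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}

\title{\bf Radiation and soliton resolution\\ for generic scalar field equations on the line}
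\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study the equation $u_{tt}-u_{xx}+W'(u)=0$ on the line, for potentials with finitely many nondegenerate vacua. For Baire-generic $W$ we prove the soliton resolution conjecture, in the uniform norm and in local energy norms: every solution that stays bounded in the energy space approaches, as $t\to\infty$, a finite sum of decoupled solitons whose velocities converge. We assume no symmetry, smallness or weighted decay of the data, and no spectral property of the solitons. The result covers all finite-energy solutions of generic $C^{2,\beta}$-small perturbations of the $\phi^4$ model, and all bounded solutions of generic perturbations of the focusing Klein--Gordon equation. The proof has two parts. A potential for the stress-energy tensor is convex up to a power-saving error, so that limits of translates of a solution emit no radiation. We then place Dirac masses in a high derivative of $W$. They turn oscillations of the tail of a solution into radiation of arbitrarily high frequency, and a non-radiating solution whose tail does not oscillate is a traveling wave.
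\end{abstract}

\noindent\textbf{Keywords:} Soliton resolution; kinks; nonlinear Klein--Gordon equation; radiation damping; generic nonlinearity; completely monotone functions.

\medskip\noindent\textbf{MSC codes:} 35L71, 35B40, 35C08, 37K40.

%=====================================================================
\section{Introduction}\label{sec:intro}
%=====================================================================

This paper is concerned with the large-time dynamics of the scalar field equation
\begin{equation}\label{eq:main}
u_{tt}-u_{xx}+W'(u)=0,\qquad x\in\R,\quad u(t,x)\in\R .
\end{equation}
The standard examples are the $\phi^4$ model, $W=\frac14(1-u^2)^2$, whose solitons are kinks joining two vacua, and the focusing Klein--Gordon equation, $W=\frac12u^2-\frac14u^4$, whose solitons are pulses. The soliton resolution conjecture predicts that a solution bounded in the energy space separates into finitely many Lorentz-boosted solitons and a dispersing remainder. The breathers of the sine-Gordon equation show that this fails for some $W$. The conjecture is therefore made for generic equations; see \cite[\S1]{KK20}, as well as \cite{Sof06} and the numerical evidence in \cite{KMV04}. We know of no published proof for a nonintegrable equation \eqref{eq:main} that has solitons. We prove it here for Baire-generic potentials, for all large times and without symmetry, with a remainder that tends to zero uniformly and in local energy (Theorem~\ref{thm:res}).

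Our starting point is the ionization theorem of Bal \cite[Theorem~2.10]{Bal26} for splitting schemes. A state that persists under such a scheme must emit nothing at any resonant energy. The scheme acts by kicks, that is, by Dirac masses in time, which reach arbitrarily high energies, and the resulting conditions cannot all be met. No perturbation theory around a bound state is involved. Equation \eqref{eq:main} is autonomous, but the field can be made to kick itself. If a high derivative of $W$ contains a Dirac mass at a level $c$, the differentiated equation receives a kick whenever $u$ crosses $c$. In \cite{Bal26} cancellations are excluded by counting the zeros of an entire function. Here they are excluded by giving all kicks the same sign.

The first step is to produce solutions that emit nothing. Dispersion on the line is too weak for the usual Duhamel argument, and distant solitons might exchange waves forever. We use the conservation laws instead. The stress-energy tensor is the Hessian of a Lipschitz function $\Psi(t,x)$. Where a slowly varying function touches $\Psi$ from above, the field is close to a vacuum and its pressure is almost nonnegative. It follows that $\Psi$ is convex at scale $L$ up to an error $O(L^{1-\alpha})$ (Proposition~\ref{prop:convex}). As a consequence, every limit of translates of a solution carries all of its energy at a single velocity (Theorem~\ref{thm:limits}). We call such solutions \emph{non-radiating}. This step requires no genericity.

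The second step classifies the non-radiating solutions (Theorem~\ref{thm:rigid}). The potentials that admit unwanted ones form a countable union of closed sets, so that it suffices to examine well-chosen test potentials. These are exactly quadratic near the vacua and have kicks at a dense set of slightly larger levels. If $u$ has an extremum at such a level along a light ray, and the extremal value changes from ray to ray, then a singular wave escapes to infinity. If the value does not change, the field exerts a constant force along a curve of extrema, which finite momentum forbids. Letting the kicked levels approach the vacuum, we find that the tail of the solution has one sign. Bernstein's theorem then shows that the tail is a single exponential, and this determines the solution.

\medskip\noindent{\bf Related work.} For the sine-Gordon equation, resolution into kinks and breathers is obtained by inverse scattering \cite{CLL20}. For nonintegrable equations \eqref{eq:main}, the closest results describe solutions near given solitons. The $\phi^4$ kink is asymptotically stable under small odd perturbations \cite{KMM17}, and so are more general kinks under a Fermi golden rule \cite{CM23}, by the radiation damping mechanism of \cite{SW99}. Small perturbations without symmetry are treated in \cite{KMMV21} under a repulsivity condition, and pure kink-antikink pairs in \cite{JKL22}. The nonexistence of breathers was studied formally in \cite{SK87}, near the sine-Gordon equation in \cite{BMW94,Den93}, and for small single-bump breathers and generic analytic odd nonlinearities in \cite{GGSZ}; see also \cite{KM25}. For large data, resolution is known for damped Klein--Gordon equations \cite{BRS17,CMY21} and for radial energy-critical waves \cite{DKM13,JL23}. Global attraction holds when the nonlinearity acts at one point \cite{KK07}, and a compact attractor exists for Schr\"odinger equations in high dimensions \cite{Tao07}.

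Several of our tools come from elsewhere. The reduction to a rigidity theorem for limit solutions follows \cite{MM00,KK07}. Writing a divergence-free symmetric tensor in the plane through a potential goes back to Airy, and the convexity of that potential for positive tensors is exploited in \cite{Ser18}. Convex functions of $x/t$ are used in $N$-body scattering \cite{Gra90}. Testing convexity by touching from above comes from the theory of viscosity solutions \cite{ALL97}, and the separation of incoming from outgoing waves is due to Enss \cite{Ens78}.

\medskip\noindent{\bf Outline.} The results are stated in section~\ref{sec:results}. Limits of translates are studied in section~\ref{sec:limits} and classified in section~\ref{sec:rigid}, and the resolution is derived in section~\ref{sec:res}. Standard facts about \eqref{eq:main} are gathered in the appendix.

\medskip\noindent{\bf Notation.} Points of space-time are written $X=(t,x)$. The symbols $\nabla$ and $\Delta$ denote the Euclidean gradient and Laplacian in \emph{both} variables, and $\Box=\partial_t^2-\partial_x^2$. For a velocity $v$ we put $\ee_v=(1,v)$, $\partial_v=\partial_t+v\partial_x$ and, if $|v|<1$, $\gamma_v=(1-v^2)^{-1/2}$. The null coordinates are $\xi=(x-t)/2$ and $\eta=(x+t)/2$. Thus $\partial_\xi=\partial_x-\partial_t$, $\partial_\eta=\partial_x+\partial_t$, and \eqref{eq:main} reads $u_{\xi\eta}=W'(u)$. A null line is a line on which $\xi$ or $\eta$ is constant. We write $\jap t=(1+t^2)^{1/2}$, and $\Lambda^p$ for the functions whose distributional derivatives of order at most $p$ are locally bounded. The value of $C$ may differ between occurrences.

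%=====================================================================
\section{Setting and main results}\label{sec:results}
%=====================================================================

\subsection{Setting}\label{sec:setting}

We fix a finite nonempty set $\V\subset\R$ of vacua, masses $m_\nu>0$ for $\nu\in\V$, and an exponent $\beta\in(0,1)$. We put $d(u)=\operatorname{dist}(u,\V)$ and $\alpha=\beta/30$. All potentials in this paper satisfy the following condition.

\begin{assumption}\label{ass:W}
$W\in C^{2,\beta}_{\rm loc}(\R)$, and $W(\nu)=W'(\nu)=0$, $W''(\nu)=m_\nu^2$ for $\nu\in\V$.
\end{assumption}

\noindent{\bf Solutions and solitons.} A continuous distributional solution of \eqref{eq:main} on a time interval is \emph{bounded by $M$} if
\begin{equation}\label{eq:bounded}
\sup_t\int_\R\rho(u)\,dx\le M,\qquad\rho(u)=u_t^2+u_x^2+d(u)^2 .
\end{equation}
It is \emph{bounded} if this holds for some $M$. Its limits $\nu_\pm=u(t,\pm\infty)$ are then vacua independent of $t$ (Fact~\ref{fact:basic}). A \emph{soliton} is a nonconstant bounded solution $Q(x)$ that does not depend on time. There are finitely many solitons up to translation (Fact~\ref{fact:solitons}), and each gives the traveling waves $Q(\gamma_v(x-vt-y))$, $|v|<1$.

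\medskip\noindent{\bf Families of potentials.} We call $W$ \emph{locally quadratic} if $W(u)=\frac12m_\nu^2(u-\nu)^2$ near each $\nu\in\V$.

\begin{definition}\label{def:family}
A \emph{family of potentials} is an affine space $W_0+\X$, where $W_0\in C^\infty(\R)$ is locally quadratic and $\X$ is a Fr\'echet space with continuous inclusions
\[
C_c^\infty(\R\setminus\V)\subset\X\subset C^{2,\beta}_{\rm loc}(\R),
\]
the first of which is dense.
\end{definition}

The main example is the closure $\X_\beta$ of $C_c^\infty(\R\setminus\V)$ in $C^{2,\beta}(\R)$. For every smooth $W$ satisfying Assumption~\ref{ass:W}, the space $W+\X_\beta$ is a family. Indeed, $W$ differs from a locally quadratic $W_0$ by a function in $C_c^\infty(\R)$ which is $O(d^3)$, and cutting this function off at distance $\delta$ from $\V$ changes it by $O(\delta^{1-\beta})$ in $C^{2,\beta}$. One may also take for $\X$ the Schwartz functions vanishing to infinite order on $\V$, which gives a family of $C^\infty$ potentials.

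\subsection{Soliton resolution}

\begin{theorem}[Soliton resolution]\label{thm:res}
Every family of potentials contains a dense $G_\delta$ set $\G$ with the following property. Let $W\in\G$, and let $u$ be a bounded solution on $[0,\infty)$. Then there are $N\ge0$, solitons $Q_1,\dots,Q_N$, velocities $-1<v_1\le\dots\le v_N<1$ and $C^1$ functions $y_j$, with
\[
\dot y_j(t)\to v_j,\qquad y_{j+1}(t)-y_j(t)\to\infty\qquad(t\to\infty),
\]
such that the superposition
\[
S(t,x)=\nu_-+\sum_{j=1}^N\Big(Q_j\big(\gamma_{v_j}(x-y_j(t))\big)-Q_j(-\infty)\Big)
\]
satisfies, as $t\to\infty$:
\\[1mm]
\textup{(a)} $\|u(t)-S(t)\|_{L^\infty(\R)}\to0$;
\\[1mm]
\textup{(b)} $\sup_{|y|\le ct}\int_{y-1}^{y+1}|\nabla(u-S)(t,x)|^2\,dx\to0$ for every $c<1$.
\end{theorem}

The same holds as $t\to-\infty$, by time reversal. For kink models the boundedness of the solution is automatic. We write $E(u)=\int\big(\frac12|\nabla u|^2+W(u)\big)\,dx$ for the energy.

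\begin{corollary}[Kink models]\label{cor:kinks}
Let $W\in\G$ be positive outside $\V$, with $\liminf_{|u|\to\infty}W(u)>0$.
\\[1mm]
\textup{(a)} Theorem~\ref{thm:res} applies to every solution of finite energy, and $\sum_j\gamma_{v_j}E(Q_j)\le E(u)$.
\\[1mm]
\textup{(b)} Suppose that $\V$ has two points, and let $E_0$ be the energy of the kink. If $\nu_-=\nu_+$ and $E(u)<2E_0$, then $N=0$. If $\nu_-\ne\nu_+$ and $E(u)<3E_0$, then $N=1$.
\end{corollary}

The corollary applies to $W=\frac14(1-u^2)^2+g$ for generic small $g\in\X_\beta$. By (b), the moving kinks then attract every solution of their topological class whose energy is too low to create an additional pair. Both results are proved in section~\ref{sec:res}.

\begin{remark}[Scope]\label{rem:scope}
\textup{(i)} Some potentials must be excluded, since $W=1-\cos u$ with $\V=\{0\}$ has breathers. \textup{(ii)} We do not decide whether a prescribed potential, such as the unperturbed $\phi^4$ potential, belongs to $\G$. The proof needs locally quadratic potentials to be dense in the family, so it does not give genericity near $\phi^4$ in the $C^\infty$ topology. \textup{(iii)} We do not claim that $u-S$ is asymptotic to a free wave. Quadratic and cubic terms in $W'$ are long-range on the line.
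\end{remark}

\subsection{Non-radiating solutions}

The following definition is designed to be stable under limits. In it, $\Phi$ plays the role of the stress potential of section~\ref{sec:stress}. Its meaning is given by Lemma~\ref{lem:conc}: the energy of $U$ stays within a distance $o(|t|)$ of the line $x=vt$.

\begin{definition}\label{def:nonrad}
A solution $U$ on $\R^2$ is \emph{non-radiating}, with velocity $v\in[-1,1]$ and constant $M$, if it is bounded by $M$ and there is an $M$-Lipschitz function $\Phi$ on $\R^2$ such that $\Phi_x(0,\cdot)$ has total variation at most $M$, and
\begin{gather}
\Phi_{\xi\xi}\ge U_\xi^2,\qquad\Phi_{\eta\eta}\ge U_\eta^2\qquad\text{as distributions},\label{eq:N1}\\
|\Phi(X+L\ee_v)-\Phi(X)|\le M|L|^{1-\alpha}\qquad(X\in\R^2,\ L\in\R).\label{eq:N2}
\end{gather}
\end{definition}

\begin{theorem}[Limits of translates]\label{thm:limits}
Let $W$ satisfy Assumption~\ref{ass:W}, and let $u$ be a bounded solution on $[0,\infty)$. Let $X_n=(t_n,x_n)$ with $t_n\to\infty$ and $x_n/t_n\to v\in[-1,1]$, and put $u_n=u(X_n+\cdot)$.
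\\[1mm]
\textup{(a)} A subsequence of $(u_n)$ converges locally uniformly to a non-radiating solution $U$ with velocity $v$.
\\[1mm]
\textup{(b)} If $|v|<1$, then $\nabla u_n(0,\cdot)\to\nabla U(0,\cdot)$ in $L^2_{\rm loc}(\R)$ along this subsequence.
\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Every family of potentials contains a dense $G_\delta$ set $\G$ such that, for $W\in\G$, a non-radiating solution with velocity $v$ is either a vacuum or a traveling soliton $Q(\gamma_v(x-vt))$ with $|v|<1$.
\end{theorem}

The set $\G$ of Theorem~\ref{thm:res} is the one of Theorem~\ref{thm:rigid}. These two theorems are proved in sections~\ref{sec:prooflimits} and~\ref{sec:proofrigid}, respectively, after which Theorem~\ref{thm:res} follows by compactness.

%=====================================================================
\section{Limits of translates}\label{sec:limits}
%=====================================================================

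We establish the approximate convexity of the stress potential (section~\ref{sec:stress}), locate the energy of non-radiating solutions (section~\ref{sec:conc}), and deduce Theorem~\ref{thm:limits} (section~\ref{sec:prooflimits}). Constants may depend on $W$ and on the bound $M$.

\subsection{The stress potential}\label{sec:stress}

Let $u$ be a bounded solution on $[0,\infty)$ or on $\R$. By the conservation laws \eqref{eq:cons}, there is a function $\Psi$, the \emph{stress potential} of $u$, with
\[
\Psi_x=\int_{-\infty}^x\big(\tfrac12|\nabla u|^2+W(u)\big)\,dx',\qquad\Psi_t=\int_{-\infty}^xu_tu_x\,dx' .
\]
Since $|W(u)|\le Cd(u)^2$ on the range of $u$, the function $\Psi$ is Lipschitz and the total variation of $\Psi_x(t,\cdot)$ is bounded. Its Hessian is given by
\begin{equation}\label{eq:hess}
\Psi_{xx}=\tfrac12|\nabla u|^2+W(u),\qquad\Psi_{tx}=u_tu_x,\qquad\Psi_{tt}=\tfrac12|\nabla u|^2-W(u).
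\end{equation}
In particular $\Psi_{\xi\xi}=u_\xi^2$, $\Psi_{\eta\eta}=u_\eta^2$, $\Delta\Psi=|\nabla u|^2$, and
\begin{equation}\label{eq:pressure}
\partial_v^2\Psi=(u_x+vu_t)^2+(1-v^2)\mathcal L,\qquad\mathcal L=\tfrac12(u_t^2-u_x^2)-W(u).
\end{equation}
Let $\phi\ge0$ be smooth, supported in the unit disc of $\R^2$ and of integral $1$. We put $\phi_\ell=\ell^{-2}\phi(\cdot/\ell)$ and $\Psi^\ell=\phi_\ell*\Psi$.

\begin{lemma}[Pressure at a contact point]\label{lem:contact}
Let $\ell$ be large enough, $\eps=\ell^{-7}$, and $X=(t,x)$ with $t\ge9\ell$. Suppose that
\begin{equation}\label{eq:contact}
\Psi^\ell(X+Y)+\Psi^\ell(X-Y)-2\Psi^\ell(X)\le10\eps|Y|^2\qquad\text{for }|Y|=8\ell .
\end{equation}
Then $\partial_v^2\Psi^\ell(X)\ge-C\eps^{1+\beta/14}$ for $|v|\le2$.
\end{lemma}

\begin{proof}
Let $D_r$ be the disc of radius $r$ centered at $X$.

\emph{Step 1: the gradient is small.} The function $\Psi^\ell$ is subharmonic. By Jensen's formula, its mean over $\partial D_{8\ell}$ exceeds $\Psi^\ell(X)$ by
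\[
\frac1{2\pi}\int_{|Y|<8\ell}\log\frac{8\ell}{|Y|}\,\Delta\Psi^\ell(X+Y)\,dY\ \ge\ \frac{\log2}{2\pi}\int_{D_{4\ell}}\Delta\Psi^\ell\ \ge\ \frac{\log2}{2\pi}\int_{D_{3\ell}}|\nabla u|^2 .
\]
Hence \eqref{eq:contact} gives $\int_{D_{3\ell}}|\nabla u|^2\le C\eps\ell^2$.

\emph{Step 2: $u$ is close to a vacuum.} Let $\bar u$ be the mean of $u$ over $D_{3\ell}$. By Poincar\'e's inequality, $\int_{D_{3\ell}}|u-\bar u|^2\le C\eps\ell^4=C\ell^{-3}$. The function $u$ is bounded and $\frac12$-H\"older (Fact~\ref{fact:basic}). So if $|u-\bar u|=b$ at a point of $D_{3\ell}$, then $|u-\bar u|\ge b/2$ on a part of $D_{3\ell}$ of area at least $b^4/C$, and $b^6\le C\ell^{-3}$. By \eqref{eq:bounded}, $d(u)\le C\ell^{-1/2}$ somewhere on the diameter of $D_{3\ell}$ at time $t$. There is therefore a vacuum $\nu$ such that $w=u-\nu$ satisfies $|w|\le C\ell^{-1/2}$ on $D_{3\ell}$. For large $\ell$ this implies $|w|\le C|W'(u)|$ there, and Lemma~\ref{lem:cacc} gives $\int_{D_\ell}w^2\le C\eps\ell^2$.

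\emph{Step 3: conclusion.} By the equation and Assumption~\ref{ass:W},
\[
\mathcal L=\tfrac14\Box(w^2)+\tfrac12wW'(u)-W(u)=\tfrac14\Box(w^2)+O(|w|^{2+\beta})\qquad\text{on }D_{3\ell}.
\]
Moving $\Box$ onto $\phi_\ell$, we get $|\phi_\ell*\mathcal L(X)|\le C\eps(\ell^{-2}+\ell^{-\beta/2})\le C\eps^{1+\beta/14}$. The claim follows from \eqref{eq:pressure}.
\end{proof}

\begin{proposition}[Approximate convexity]\label{prop:convex}
There is $C$ such that for $X_0=(t_0,x_0)$ with $t_0\ge0$, $|v|\le2$, $L>0$ and $0\le s\le L$,
\[
\Psi(X_0+s\ee_v)\le\Big(1-\frac sL\Big)\Psi(X_0)+\frac sL\,\Psi(X_0+L\ee_v)+CL^{1-\alpha}.
\]
\end{proposition}

\begin{proof}
Since $\Psi$ is Lipschitz, we may assume that $L$ is large. Put $\eps=L^{-1+\alpha}$ and $\ell=\eps^{-1/7}$. We use the coordinates $s=t-t_0$, $y=x-x_0-vs$, in which $\partial_v=\partial_s$. Let $\lambda(s)$ be the sum of the first two terms on the right-hand side of the claim, and
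\[
\varphi(s,y)=\lambda(s)+L^{-1-\alpha}s(L-s)+\eps y^2 .
\]
The function $\Psi^\ell-\varphi$ attains its maximum over the strip $\ell\le s\le L-\ell$ at some point $X$.

Suppose that $9\ell\le s(X)\le L-9\ell$. Then \eqref{eq:contact} holds, because the second differences of $\varphi$ are at most $2(1+v^2)\eps|Y|^2$. Also $\partial_v^2\Psi^\ell(X)\le\partial_v^2\varphi=-2L^{-1-\alpha}$. For large $L$ this contradicts Lemma~\ref{lem:contact}, since
\[
(1-\alpha)(1+\beta/14)\ge1+\beta/28>1+\alpha .
\]
So $s(X)$ is within $9\ell$ of $0$ or of $L$. The Lipschitz bounds for $\Psi$ and $\lambda$ then show that the maximum is at most $C\ell+\sup_y(C|y|-\eps y^2)\le CL^{1-\alpha}$. Taking $y=0$ and using $|\Psi^\ell-\Psi|\le C\ell$ gives the claim for $\ell\le s\le L-\ell$. For the other values of $s$ it follows from the Lipschitz bounds.
\end{proof}

\begin{corollary}\label{cor:slopes}
The limit $h(v)=\lim_{t\to\infty}\Psi(t\ee_v)/t$ exists uniformly in $|v|\le2$, and $h$ is Lipschitz. For every $L>0$,
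\begin{equation}\label{eq:slopes}
\limsup_{t\to\infty}\ \sup_{|v|\le2}\big|\Psi((t+L)\ee_v)-\Psi(t\ee_v)-Lh(v)\big|\le CL^{1-\alpha}.
\end{equation}
\end{corollary}

\begin{proof}
Write $\sigma(a,b)=(\Psi(b\ee_v)-\Psi(a\ee_v))/(b-a)$ for $0\le a<b$. If $L\le L'\le2L$, Proposition~\ref{prop:convex} gives
\[
\sigma(a,a+L)\le\sigma(a,a+L')+CL^{-\alpha},\qquad\sigma(b-L,b)\ge\sigma(b-L',b)-CL^{-\alpha},
\]
for $a\ge0$ and $b\ge L'$. By repeated doubling and summation of a geometric series, both inequalities hold for all $L'\ge L$. The first one, with $a=0$, shows that $\limsup\sigma(0,L)\le\liminf\sigma(0,L')$, so that $h(v)$ exists. The convergence is uniform and $h$ is Lipschitz, because the functions $v\mapsto\Psi(t\ee_v)/t$ have a common Lipschitz constant. Letting $L'\to\infty$ in the first inequality, and taking $b=L'=t+L$ in the second, we obtain
\[
\sigma(0,t+L)-CL^{-\alpha}\le\sigma(t,t+L)\le h(v)+CL^{-\alpha}.
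\]
This implies \eqref{eq:slopes}.
\end{proof}

\subsection{Concentration of non-radiating solutions}\label{sec:conc}

For a given velocity $v$ and $\eps,R>0$ we consider the exterior regions
\[
\Omega^\pm_{\eps,R}=\{(t,x):\ \pm(x-vt)>R+\eps|t|\}.
\]

\begin{lemma}[Concentration]\label{lem:conc}
Let $U$ be non-radiating with velocity $v$, and let $\Phi$ be as in Definition~\ref{def:nonrad}.
\\[1mm]
\textup{(a)} If $|v|=1$, then $U$ is a vacuum.
\\[1mm]
\textup{(b)} $\Delta\Phi$ is a positive measure, and $\Delta\Phi(TK)=o(T)$ as $T\to\infty$ for every compact $K\subset\R^2$ disjoint from the line $x=vt$.
\\[1mm]
\textup{(c)} For every $\eps>0$, $\int_{|x-vt|\ge\eps|t|}\rho(U)(t,x)\,dx\to0$ as $|t|\to\infty$.
\\[1mm]
\textup{(d)} For all $\eps,\delta>0$ there is $R$ such that $|U-\nu_\pm|<\delta$ on $\Omega^\pm_{\eps,R}$.
\end{lemma}

\begin{proof}
(a) On each line of direction $\ee_v$, the function $\Phi$ is convex by \eqref{eq:N1} and sublinear by \eqref{eq:N2}, hence constant. Then \eqref{eq:N1} gives $\partial_vU=0$, and the equation gives $W'(U)=0$. Since the vacua are isolated zeros of $W'$, $U\equiv\nu_+$.

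(b) Adding the inequalities \eqref{eq:N1} gives $\Delta\Phi\ge|\nabla U|^2$. The limits $\kappa_\pm=\Phi_x(0,\pm\infty)$ exist. By \eqref{eq:N2}, $\Phi(TX)/T$ converges locally uniformly to the function equal to $\kappa_\pm(x-vt)$ for $\pm(x-vt)\ge0$, which is harmonic off the line. The Laplacian of $\Phi(T\cdot)/T$ is the positive measure $K\mapsto T^{-1}\Delta\Phi(TK)$, and the claim follows.

(c) We may assume $\eps<1$ and consider $t=T\to+\infty$. Take
\[
K=\{1-\eps/4\le t\le1,\ \eps/2\le|x-v|\le5\}.
\]
By (b), applied to a compact neighborhood of $K$, and by Lemma~\ref{lem:cacc}, $\int_{TK}(|\nabla U|^2+W'(U)^2)=o(T)$. So there is a time $t_*\in[(1-\eps/4)T,T]$ at which $|\nabla U|^2+W'(U)^2$ has integral $o(1)$ over the two intervals $\eps T/2\le|x-vT|\le5T$. If $I$ is one of them, then at this time
\[
\sup_Id(U)^2\le M/|I|+2M^{1/2}\|U_x\|_{L^2(I)}=o(1).
\]
Hence $d(U)\le C|W'(U)|$ on $I$, and $\int_I\rho(U)(t_*,x)\,dx=o(1)$. By Fact~\ref{fact:small}, the integral of $\rho(U)(T,\cdot)$ over $\eps T\le|x-vT|\le4T$ is $o(1)$. The remaining set lies in $\{|x|\ge3T\}$. There we apply Fact~\ref{fact:small} from time $0$, on the half-lines $|x|\ge2T$.

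(d) On a half-line, $\sup d(U)^2\le\int\rho(U)\,dx$. For large $|t|$ we use (c), and for bounded $t$ we use Fact~\ref{fact:small} from time $0$. If $\delta$ is small and $d(U)<\delta$ on a half-line, then by continuity $U$ stays near a single vacuum there.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limits}}\label{sec:prooflimits}

(a) By Fact~\ref{fact:basic}(c) and the Arzel\`a--Ascoli theorem, along a subsequence $u_n\to U$ and
\[
\Psi(X_n+X)-\Psi(X_n)-h(v)t\to\Phi(X)
\]
locally uniformly in $X=(t,x)$. The Lipschitz and variation bounds pass to $\Phi$. Moreover $\Phi_{\xi\xi}$ and $\Phi_{\eta\eta}$ are the weak limits of $(\partial_\xi u_n)^2$ and $(\partial_\eta u_n)^2$, which gives \eqref{eq:N1}. Finally, $X_n+X=(t_n+t)\ee_{v_n}$ with $v_n\to v$. So \eqref{eq:slopes} yields \eqref{eq:N2}, with a constant independent of $X$ and $L$.

(b) Let $q_n=\partial_\xi(u_n-U)$. Then $\partial_\eta q_n=W'(u_n)-W'(U)\to0$ locally uniformly, so that $q_n(t,x)-q_n(0,x-t)\to0$ locally uniformly. Suppose that $\int_{-A}^Aq_n(0,x)^2\,dx\to\kappa>0$ along a further subsequence. Since $q_n\rightharpoonup0$ in $L^2_{\rm loc}(\R^2)$, the measure $\Phi_{\xi\xi}-U_\xi^2$ is the weak limit of $q_n^2$. Hence $2\Delta\Phi\ge\Phi_{\xi\xi}$ gives mass at least $\kappa T$ to the set $\{T\le t\le2T,\ |x-t|\le A\}$, for every $T$. As $v\ne1$, this contradicts Lemma~\ref{lem:conc}(b). The derivative $\partial_\eta$ is treated in the same way. \qed

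%=====================================================================
\section{Rigidity of non-radiating solutions}\label{sec:rigid}
%=====================================================================

In sections~\ref{sec:tails}--\ref{sec:sign}, $W$ is locally quadratic and $U$ is a non-radiating solution with velocity $|v|<1$. We show that the tails of $U$ are smooth, that kicks prevent them from oscillating, and that tails which do not oscillate belong to traveling waves. General potentials are reached by Baire's theorem in section~\ref{sec:proofrigid}.

\subsection{Regularity of the tails}\label{sec:tails}

The next lemma expresses that nothing is emitted at high frequency. It requires no smoothness of $W$ beyond Assumption~\ref{ass:W} away from the vacua.

\begin{lemma}[Smooth tails]\label{lem:tails}
Let $\eps=(1-|v|)/4$. There is $R$ such that $U$ is $C^\infty$ on $\Omega^+_{\eps,R}\cup\Omega^-_{\eps,R}$.
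\end{lemma}

\begin{proof}
We treat the right-hand region. Put $w=U-\nu_+$ and $m=m_{\nu_+}$. By Lemma~\ref{lem:conc}(d), there is $R_0$ such that $(\Box+m^2)w=0$ and $|w|=d(U)$ on $\Omega^+_{\eps,R_0}$. Let $g(t)=vt+R_0+\eps\jap t$, let $\chi$ be smooth with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and put $z=\chi(x-g(t))\,w$. Then $(\Box+m^2)z=F$, where $F(t)$ is supported in $[g(t),g(t)+1]$ and bounded in $L^2$, hence in $L^1$.

Let $\omega(k)=(m^2+k^2)^{1/2}$, $B=\omega(-i\partial_x)$ and $\psi=Bz+iz_t$. Then $\partial_t(e^{itB}\psi)=ie^{itB}F$, and $\|\psi(t)\|_{L^2}\to0$ as $t\to\pm\infty$ by Lemma~\ref{lem:conc}(c). Thus, for both signs,
\begin{equation}\label{eq:duhamel}
\psi(t)=-i\int_0^{\pm\infty}e^{isB}F(t+s)\,ds,
\end{equation}
as an improper integral in $L^2$. The agreement of the two integrals says that the Fourier transform of $F$ vanishes on the mass shell. It is the counterpart of the vanishing on the resonant spheres in \cite{Bal26}.

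Choose a smooth partition $1=\pi_-+\pi_0+\pi_+$ of the frequency axis, with $\pi_0$ compactly supported and $\pm(\omega'(k)-v)\ge2\eps$ on $\supp\pi_\pm$. The function $\pi_0(-i\partial_x)\psi(t)$ has bounded $x$-derivatives of all orders. For $\pi_\pm(-i\partial_x)\psi(t)$ we use \eqref{eq:duhamel} with the same sign. The operator $\pi_\pm(-i\partial_x)e^{isB}$ has the kernel
\[
\frac1{2\pi}\int e^{i(x-y)k+is\omega(k)}\pi_\pm(k)\,dk .
\]
If $\pm s\ge0$, $x\ge g(t)+2$, $y\le g(t+s)+1$ and $k\in\supp\pi_\pm$, the derivative of the phase satisfies
\[
x-y+s\omega'(k)\ge1+s(\omega'(k)-v)-\eps|s|\ge1+\eps|s| .
\]
Its derivative of order $j\ge2$ is $O(|s|\jap k^{1-j})$. Each integration by parts therefore gains a factor $\jap s^{-1}\jap k^{-1}$, and all $x$-derivatives of the kernel are $O(\jap s^{-2})$ there. It follows that all $x$-derivatives of $\psi$ are bounded on $\{x>g(t)+2\}$.

Now $z_t=\operatorname{Im}\psi$ and $z=B^{-1}\operatorname{Re}\psi$. The kernel of $B^{-1}$ is integrable, and away from the diagonal it is smooth with exponentially decaying derivatives. So all $x$-derivatives of $z$ and $z_t$ are bounded on $\{x>g(t)+3\}$. There $z=w$, and the equation provides the remaining derivatives.
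\end{proof}

\subsection{Kicked potentials}\label{sec:kicks}

\begin{definition}\label{def:kicked}
Let $J\subset\R$ be open. A locally quadratic potential $W$ is \emph{kicked on $J$} if $W$ and $f=W'$ do not vanish on $J$ and, for some odd $p\ge3$,
\[
f\in\Lambda^p,\qquad f^{(p+1)}-\mu\in L^\infty_{\rm loc},
\]
where $\mu$ is a finite positive measure whose atoms are dense in $J$.
\end{definition}

\begin{lemma}[No grazing at a kick]\label{lem:graze}
Let $W$ be kicked on $J$. Then $U\in\Lambda^{p+1}\subset C^3(\R^2)$. At a point where the value of $U$ is an atom of $\mu$, $U_\eta=0$ if and only if $U_\xi=0$.
\end{lemma}

\begin{proof}
We regard $U$ as a function of $(\xi,\eta)$.

\emph{Step 1: regularity.} Let $I$ be a bounded interval, and $\eps,R$ as in Lemma~\ref{lem:tails}. For $\eta_+$ and $-\eta_-$ large, the segments $I\times\{\eta_\pm\}$ lie in $\Omega^\pm_{\eps,R}$, where $U$ is smooth. By the equation,
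\begin{equation}\label{eq:transport}
U_\xi(\xi,\eta)=U_\xi(\xi,\eta_+)-\int_\eta^{\eta_+}f(U(\xi,\eta'))\,d\eta' .
\end{equation}
If $U\in\Lambda^j$ with $0\le j\le p$, then $f(U)\in\Lambda^j$, so that $U_\xi\in\Lambda^j$. In the same way $U_\eta\in\Lambda^j$. By induction $U\in\Lambda^{p+1}$. Taking $\eta=\eta_-$ in \eqref{eq:transport}, we also see that
\begin{equation}\label{eq:noemission}
\mathcal I(\xi)=\int_{\eta_-}^{\eta_+}f(U(\xi,\eta))\,d\eta\quad\text{is a $C^\infty$ function of }\xi\in I .
\end{equation}

\emph{Step 2: all kicks have the same sign.} Suppose that $\mu(\{c\})=\kappa>0$ and that $U=c$, $U_\eta=0$, $U_\xi\ne0$ at a point $(\xi_0,\eta_0)$, which we may assume interior to $I\times[\eta_-,\eta_+]$. Let $\theta_n\ge0$ be mollifiers on $\R$ and $f_n=\theta_n*f$. On the range of $U$, the derivatives of $f_n$ of order at most $p$ are bounded uniformly in $n$, and $f_n^{(p+1)}\ge\kappa\,\theta_n(\cdot-c)-C$. Since $p+1$ is even, the chain rule gives
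\begin{equation}\label{eq:positive}
\partial_\xi^{p+1}f_n(U)=f_n^{(p+1)}(U)\,U_\xi^{p+1}+O(1)\ \ge\ \kappa\,\theta_n(U-c)\,U_\xi^{p+1}-C
\end{equation}
almost everywhere on $I\times[\eta_-,\eta_+]$.

\emph{Step 3: conclusion.} Near $(\xi_0,\eta_0)$, the set $\{U=c\}$ is a $C^1$ graph $\xi=A(\eta)$, $|\eta-\eta_0|\le r$, on which $U_\xi\ne0$, and $A'(\eta_0)=0$. Multiply \eqref{eq:positive} by a test function $\zeta(\xi)\ge0$ supported near $\xi_0$, and integrate. We discard the nonnegative term $\theta_n(U-c)U_\xi^{p+1}$ away from the graph and let $n\to\infty$. This gives
\[
\kappa\int_{\eta_0-r}^{\eta_0+r}\zeta(A(\eta))\,|U_\xi(A(\eta),\eta)|^p\,d\eta\le\int\big(\mathcal I^{(p+1)}+C\big)\zeta\,d\xi\le C'\int\zeta\,d\xi,
\]
by \eqref{eq:noemission}. Hence the set of $\eta\in[\eta_0-r,\eta_0+r]$ with $|A(\eta)-\xi_0|\le\tau$ has measure $O(\tau)$ as $\tau\to0$. This contradicts $A'(\eta_0)=0$. The other implication is symmetric.
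\end{proof}

We say that a continuous function on $\R^2$ has a \emph{bump of height $c$} if $c$ is its maximum or its minimum over a compact segment of a null line, and is attained at neither endpoint. Bumps are stable: a function that is uniformly close on the segment has a bump of nearby height.

\begin{proposition}[Absence of bumps]\label{prop:bumps}
If $W$ is kicked on $J$, then $U$ has no bump with height in $J$.
\end{proposition}

\begin{proof}
Suppose that there is a bump of height $c\in J$, say a maximum on $\{\xi_0\}\times[\eta_1,\eta_2]$. The other cases are treated in the same way. For $\xi$ in an open interval $I\ni\xi_0$, the value $H(\xi)=\max_{[\eta_1,\eta_2]}U(\xi,\cdot)$ belongs to $J$ and is attained only at interior points. We call these points \emph{tops}. At a top, $U_\eta=0$.

\emph{Step 1: tops are critical points, and $H$ is constant.} If $\nabla U=0$ at a top over $\xi$, then Taylor's formula gives
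\begin{equation}\label{eq:top}
H(\xi')\ge H(\xi)-C|\xi'-\xi|^2\qquad(\xi'\in I).
\end{equation}
Suppose that $U_\xi\ne0$ at a top over some $\xi_1\in I$. Then $H(\xi)\ge H(\xi_1)+\kappa|\xi-\xi_1|$, with $\kappa>0$, for $\xi$ close to $\xi_1$ on one side. Since $H$ is continuous and the atoms are dense, there are $\xi_n\to\xi_1$ on that side, $\xi_n\ne\xi_1$, such that $H(\xi_n)$ is an atom. By Lemma~\ref{lem:graze}, \eqref{eq:top} holds for $\xi=\xi_n$ and $\xi'=\xi_1$, which is a contradiction. So $\nabla U=0$ at every top. Then \eqref{eq:top} holds for all $\xi,\xi'\in I$, and $H\equiv c$.

\emph{Step 2: a curve of critical points.} Let $Z=\{U=c,\ \nabla U=0\}$, and let $Z'$ be the set of its accumulation points. By Step~1, $Z$ is uncountable, so that $Z'$ is a nonempty closed subset of $Z$. At $P\in Z'$ the Hessian of $U$ is singular, whence
\[
U_{\xi\xi}U_{\eta\eta}=U_{\xi\eta}^2=W'(c)^2>0 .
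\]
Thus $U_{\eta\eta}(P)\ne0$, and near $P$ the set $\{U_\eta=0\}$ is a $C^1$ graph over $\xi$. Its points are the tops of a bump of height $c$ through $P$ and of its neighbors. By Step~1, applied to that bump, the graph lies in $Z$. So $Z'$ is locally a $C^1$ graph over $\xi$. A connected component $\Gamma$ of $Z'$ is closed. It is not compact, because $\xi$ has no maximum on it. Hence $\Gamma$ is an unbounded curve.

\emph{Step 3: conclusion.} Let $\Psi\in C^2$ be the stress potential of $U$. On $\Gamma$, \eqref{eq:hess} reads $\Psi_{tt}=-W(c)$, $\Psi_{tx}=0$, $\Psi_{xx}=W(c)$. Therefore $\Psi_t+W(c)t$ and $\Psi_x-W(c)x$ are constant on $\Gamma$. Since $\nabla\Psi$ is bounded and $W(c)\ne0$, $\Gamma$ is bounded. This is a contradiction.
\end{proof}

\subsection{Tails of one sign}\label{sec:sign}

\begin{proposition}[Liouville property]\label{prop:liouville}
Suppose that, for some $\delta>0$, $U$ has no bump of height $c$ with $0<d(c)<\delta$. Then $U(X+s\ee_v)=U(X)$ for all $X$ and $s$.
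\end{proposition}

\begin{proof}
Put $w=U-\nu_+$ and $m=m_{\nu_+}$. We decrease $\delta$ so that $W$ is quadratic and $d(u)=|u-\nu_+|$ for $|u-\nu_+|\le\delta$. For $0<\eps<1-|v|$, choose $R_\eps$ with $|w|<\delta$ on $\Omega^+_{\eps,R_\eps}$, by Lemma~\ref{lem:conc}(d). Let $D$ be the union of these regions, so that $w_{\xi\eta}=m^2w$ on $D$. For $P\in\R^2$, let
\[
\Sigma_P=\{\xi\ge\xi(P),\ \eta\ge\eta(P)\}=\{x-x(P)\ge|t-t(P)|\}.
\]
If $P\in D$, then $\Sigma_P\subset D$. For every $P$ and $R$, the set $\Sigma_P\setminus\Omega^+_{\eps,R}$ is compact. In particular $w\to0$ at infinity in $\Sigma_P$, by Lemma~\ref{lem:conc}(d).

\emph{Step 1: $w$ has one sign on each quadrant.} Let $P\in D$ with $w(P)\ge0$. If $w$ took a negative value on one of the two null half-lines bounding $\Sigma_P$, then, tending to $0$ at infinity, it would have a negative interior minimum there. This would be a bump with $0<d(c)<\delta$. So $w\ge0$ on both half-lines, and repeating the argument from their points gives $w\ge0$ on $\Sigma_P$. Likewise $w\le0$ on $\Sigma_P$ if $w(P)\le0$.

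\emph{Step 2: complete monotonicity.} Suppose that $w\ge0$ on $\Sigma_P\subset D$. Integrating $w_{\xi\eta}=m^2w$ over a rectangle and using the decay, we get $w(\xi,\eta)=m^2\int_\xi^\infty\int_\eta^\infty w$ on $\Sigma_P$. By iteration and Tonelli's theorem,
\[
w(\xi,\eta)=\frac{m^{2n+2}}{(n!)^2}\int_\xi^\infty\!\!\int_\eta^\infty(\xi'-\xi)^n(\eta'-\eta)^n\,w(\xi',\eta')\,d\eta'\,d\xi'\qquad(n\ge0).
\]
Hence $(-\partial_\xi)^j(-\partial_\eta)^kw\ge0$ as distributions in the interior of $\Sigma_P$, for all $j,k\ge0$. By Fact~\ref{fact:bernstein}, $w$ is there the Laplace transform of a positive measure $\varpi$ on $[0,\infty)^2$:
\[
w=\int e^{-\lambda\xi-\lambda'\eta}\,d\varpi(\lambda,\lambda').
\]
If $w\le0$ on $\Sigma_P$, the same holds with a negative measure. Any two quadrants have a quadrant in common, so by uniqueness $\varpi$ does not depend on $P$. The representation therefore holds on the whole open set $D$. By the equation and uniqueness again, $\varpi$ is carried by the hyperbola $\lambda\lambda'=m^2$. Parametrizing it by $v'=(\lambda-\lambda')/(\lambda+\lambda')$, we obtain
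\[
w(t,x)=\int_{(-1,1)}e^{-m\gamma_{v'}(x-v't)}\,d\varpi(v')\qquad\text{on }D,
\]
where $\varpi$ has one sign.

\emph{Step 3: only one velocity occurs.} For small $\eps$, the point $(t,vt+2\eps|t|)$ lies in $D$ when $|t|$ is large, and $w$ is bounded. Letting $t\to+\infty$, Fatou's lemma shows that $\varpi$ vanishes on $\{v'>v+2\eps\}$. Letting $t\to-\infty$ shows that it vanishes on $\{v'<v-2\eps\}$. Since $\eps$ is arbitrary, $w=ae^{-m\gamma_v(x-vt)}$ on $D$ for some $a\in\R$.

\emph{Step 4: conclusion.} Fix $s$, and let $z=U(\cdot+s\ee_v)-U$. By Step~3, $z$ vanishes on some $\Omega^+_{\eps,R}$, so that its restriction to any $\Sigma_P$ has compact support. Since $|z_{\xi\eta}|\le C|z|$, we have $|z(\xi,\eta)|\le C\int_\xi^\infty\int_\eta^\infty|z|$ on $\Sigma_P$. Iterating this Volterra inequality gives $z=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}\label{sec:proofrigid}

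For $M\in\N$, let $\B_M$ be the set of potentials satisfying Assumption~\ref{ass:W} for which there is a non-radiating solution $U$, with constant $M$ and some velocity $v$, such that
\begin{equation}\label{eq:bad}
\max_{|X|\le M,\ |s|\le M}|U(X+s\ee_v)-U(X)|\ge1/M .
\end{equation}
By Lemma~\ref{lem:conc}(a), \eqref{eq:bad} implies $|v|<1$. Suppose that $W$ belongs to no $\B_M$. Then every non-radiating solution is invariant under translation by $s\ee_v$, for all $s$. It is thus a vacuum, or $|v|<1$ and $U=Q(\gamma_v(x-vt))$ with a soliton $Q$. By Baire's theorem, it suffices to show that $\B_M\cap(W_0+\X)$ is closed and has empty interior in $W_0+\X$.

\emph{Step 1: compactness.} Let $W_n\in\B_M$ converge in $C^1_{\rm loc}$ to a potential $W$ satisfying Assumption~\ref{ass:W}. Let $U_n,v_n,\Phi_n$ be the corresponding objects, with $\Phi_n(0)=0$. By Fact~\ref{fact:basic}(c) and the Arzel\`a--Ascoli theorem, along a subsequence $v_n\to v$, and $U_n\to U$, $\Phi_n\to\Phi$ locally uniformly. The limit $U$ solves \eqref{eq:main} with potential $W$ and is bounded by $M$. The conditions of Definition~\ref{def:nonrad} pass to the limit, the variation bound and \eqref{eq:N1} by lower semicontinuity, and so does \eqref{eq:bad}. Hence $W\in\B_M$. In particular $\B_M\cap(W_0+\X)$ is closed.

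\emph{Step 2: kicked potentials in $\B_M$.} Suppose that this set has nonempty interior. By density, the interior contains a potential $W_*=W_0+g_*$ with $g_*\in C_c^\infty(\R\setminus\V)$. This potential is smooth. It is quadratic on $\{d\le2\delta\}$ for some $\delta>0$, which we take smaller than a quarter of the distance between any two vacua. For $n>1/\delta$, put
\[
J_n=\{1/n<d<\delta\},\qquad S_n=\{1/(2n)\le d\le2\delta\}.
\]
The smooth functions supported in $S_n$ are continuously embedded in $\X$. So there are $k\ge3$ and $\kappa>0$, depending on $n$, such that $W_*+g\in\B_M$ for all smooth $g$ supported in $S_n$ with $\|g\|_{C^k}\le\kappa$. By mollification and Step~1, this remains true for all $g\in C^k$ supported in the interior of $S_n$ with $\|g\|_{C^k}\le\kappa$.

Choose an odd $p\ge k$, and a finite positive measure $\mu$ carried by $J_n$ whose atoms are dense in $J_n$. Let $G$ satisfy $G^{(p+2)}=\mu$, so that $G\in\Lambda^{p+1}\subset C^k$. Let $\chi$ be smooth, supported in the interior of $S_n$, and equal to $1$ on $J_n$. We put $W_n=W_*+\tau_n\chi G$. Then $W_n^{(p+2)}-\tau_n\mu$ is locally bounded. If $\tau_n>0$ is small enough, then $W_n\in\B_M$, $\|W_n-W_*\|_{C^1}\le1/n$, and $W_n$, $W_n'$ do not vanish on $J_n$. Thus $W_n$ is kicked on $J_n$.

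\emph{Step 3: conclusion.} Let $U_n$ be non-radiating solutions for $W_n$, with constant $M$, that satisfy \eqref{eq:bad}. By Proposition~\ref{prop:bumps}, $U_n$ has no bump with height in $J_n$. By Step~1, a subsequence converges locally uniformly to a non-radiating solution $U$ for $W_*$ that satisfies \eqref{eq:bad}. Since bumps are stable, $U$ has no bump of height $c$ with $0<d(c)<\delta$. Proposition~\ref{prop:liouville} now contradicts \eqref{eq:bad}. \qed

%=====================================================================
\section{Proofs of the resolution results}\label{sec:res}
%=====================================================================

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $\G$ be as in Theorem~\ref{thm:rigid}, $W\in\G$, and let $u$ be bounded by $M$. We use the numbers $\delta_*$, $l$ and the normalized solitons of Fact~\ref{fact:solitons}.

\emph{Step 1: all limits are vacua or solitons.} Let $X_n=(t_n,x_n)$ with $t_n\to\infty$. Along a subsequence, $x_n/t_n\to v\in[-\infty,\infty]$ and $u(X_n+\cdot)\to U$ locally uniformly. If $|v|>1$, then $U$ is a vacuum by Fact~\ref{fact:small}. Otherwise Theorems~\ref{thm:limits} and~\ref{thm:rigid} apply. Hence $U$ is a vacuum, or $|v|<1$ and
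\[
U(t,x)=Q(\gamma_v(x-vt-y_0))
\]
with a normalized soliton $Q$. In the latter case $\gamma_v\|Q'\|_{L^2}^2\le M$, so that $|v|\le v_0$ for some $v_0<1$ depending only on $W$ and $M$.

\emph{Step 2: tracking the solitons.} Let $A_t=\{x:\ d(u(t,x))\ge\delta_*\}$, which is compact. Arguing by contradiction from Step~1, we find a function $\kappa(t)\to0$ with the following property. For large $t$ and every $x_0\in A_t$, there are a normalized soliton $Q$ and a point $y$, with $|y-x_0|\le l$ and $|y/t|\le v_0+\kappa(t)$, such that
\begin{equation}\label{eq:track}
\big|u(t+s,y+z)-Q\big(\gamma_{y/t}(z-sy/t)\big)\big|\le\kappa(t)\qquad(|s|\le1,\ |z|\le1/\kappa(t)).
\end{equation}
By Fact~\ref{fact:solitons}, $A_t$ then meets the window $|x-y|\le1/\kappa(t)$ only within distance $l+1$ of $y$. So $A_t$ consists of finitely many clusters of bounded diameter, whose mutual distances tend to infinity with $t$. For each large integer $n$ we choose one pair $(Q,y)$ for each cluster of $A_n$, and call the centers $y_1(n)<y_2(n)<\cdots$.

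We have $\max d(Q)\ge2\delta_*$. So \eqref{eq:track} shows that each cluster at time $n$ lies within a bounded distance of a cluster at any time $t$ with $|t-n|\le1$, and conversely. The number $N$ of clusters is therefore eventually constant. Now compare the approximations \eqref{eq:track} issued from the times $n$ and $n+1$. There are finitely many normalized solitons, and no two of them are translates of each other. Hence the soliton $Q_j$ of the $j$-th cluster is eventually independent of $n$, and $y_j(n+1)-y_j(n)-y_j(n)/n\to0$. We interpolate the values $y_j(n)$ by $C^1$ functions satisfying
\begin{equation}\label{eq:ydot}
\dot y_j(t)-y_j(t)/t\to0 .
\end{equation}
Then $y_{j+1}-y_j\to\infty$, and \eqref{eq:track} holds for $(Q_j,y_j(t))$ at all large times, with a new function $\kappa(t)\to0$. Between two consecutive clusters, and beyond the extreme ones, $u$ stays within $\delta_*$ of a single vacuum. Hence $Q_1(-\infty)=\nu_-$, $Q_j(+\infty)=Q_{j+1}(-\infty)$ and $Q_N(+\infty)=\nu_+$.

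\emph{Step 3: the velocities converge.} By Corollary~\ref{cor:slopes}, $\Psi(TX)/T\to t\,h(x/t)$ locally uniformly on the cone $|x|<2t$. Taking Laplacians, we see that the measures $K\mapsto T^{-1}\int_{TK}|\nabla u|^2$ converge vaguely on this cone to a locally finite measure $\mathfrak m$. Suppose that $y_j(T_n)/T_n\to v$ for some sequence $T_n\to\infty$. By \eqref{eq:ydot}, $\frac{d}{dt}(y_j/t)=o(1/t)$, so that $y_j(t)/t\to v$ uniformly for $t\in[T_n,2T_n]$. By \eqref{eq:track}, there is $c_0>0$, independent of $v$, such that $\int_{|x-y_j(t)|\le l}u_x^2\,dx\ge c_0$ for large $t$. Therefore $\mathfrak m$ gives mass at least $c_0$ to the segment $\{x=vt,\ 1\le t\le2\}$. This is possible for only finitely many $v\in[-v_0,v_0]$. The limit points of $y_j(t)/t$ form an interval, which must then be a single point $v_j$. By \eqref{eq:ydot}, $\dot y_j\to v_j$, and the $v_j$ are ordered because the $y_j$ are.

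\emph{Step 4: conclusion.} Let $X_n=(t_n,x_n)$ with $t_n\to\infty$, and pass to a subsequence. If $x_n-y_j(t_n)$ converges for some $j$, then $u(X_n+\cdot)$ and $S(X_n+\cdot)$ converge to the same traveling soliton. If $|x_n-y_j(t_n)|\to\infty$ for all $j$, then the limit $U$ of Step~1 satisfies $d(U(0,\cdot))\le\delta_*$ and is a vacuum. By the end of Step~2, it is also the limit of $S(X_n+\cdot)$. This proves (a). In both cases $S(X_n+\cdot)$ converges in $C^1_{\rm loc}$, so that (b) follows from Theorem~\ref{thm:limits}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kinks}]
(a) Let $\Theta$ be a primitive of $\sqrt{2W}$. A function of finite energy satisfies $\int|\partial_x\Theta(u)|\,dx\le E(u)$ and tends to vacua at $\pm\infty$. Since $|\Theta|\to\infty$ at infinity, $\|u\|_{L^\infty}$ is bounded in terms of $E(u)$. On bounded sets, $d^2\le CW$. Conservation of energy thus shows that the solution is global and bounded in the sense of \eqref{eq:bounded}. A traveling soliton has energy $\gamma_vE(Q)$, and the energy density is nonnegative, so the inequality follows from Theorem~\ref{thm:res}(a,b).

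(b) Since $Q'^2=2W(Q)$ and $Q$ takes no vacuum value, every soliton is monotone. It joins the two vacua and has energy $E_0$. Hence $N$ is even if $\nu_-=\nu_+$ and odd otherwise, while $NE_0\le E(u)$ by (a).
\end{proof}

\appendix
%=====================================================================
\section{Tools}\label{sec:tools}
%=====================================================================

We record here the elementary properties of \eqref{eq:main} used above, and the theorem of Bernstein and Bochner.

\begin{fact}[Bounded solutions]\label{fact:basic}
Let $u$ be a solution bounded by $M$.
\\[1mm]
\textup{(a)} $u$ is bounded and $\frac12$-H\"older in $(t,x)$, with constants depending only on $M$ and $\V$. The limits $u(t,\pm\infty)$ are vacua independent of $t$.
\\[1mm]
\textup{(b)} The map $t\mapsto\nabla u(t,\cdot)$ is continuous in $L^2_{\rm loc}(\R)$, and
\begin{equation}\label{eq:cons}
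\partial_t\big(\tfrac12|\nabla u|^2+W(u)\big)=\partial_x(u_tu_x),\qquad\partial_t(u_tu_x)=\partial_x\big(\tfrac12|\nabla u|^2-W(u)\big).
\end{equation}
\textup{(c)} Let $W_n\to W$ in $C^1_{\rm loc}$, and let $u_n$ be solutions for $W_n$, bounded by $M$, on time intervals that exhaust $\R$. Then a subsequence converges locally uniformly, and weakly in $H^1_{\rm loc}(\R^2)$, to a solution for $W$ that is bounded by $M$.
\end{fact}

\begin{proof}
(a) The function $d(u(t,\cdot))$ is bounded in $H^1(\R)$, and $\|u(t)-u(s)\|_{L^2}\le M^{1/2}|t-s|$. Apply the inequalities $\|g\|_{L^\infty}^2\le\|g\|_{L^2}\|g'\|_{L^2}$ and $|g(x)-g(y)|\le\|g'\|_{L^2}|x-y|^{1/2}$.

(b) The transport equations $\partial_\eta u_\xi=\partial_\xi u_\eta=W'(u)$ have a bounded right-hand side. They give the continuity, as well as $\partial_\eta(u_\xi^2)=2\partial_\xi W(u)$ and $\partial_\xi(u_\eta^2)=2\partial_\eta W(u)$, which are equivalent to \eqref{eq:cons}.

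(c) This follows from (a), the Arzel\`a--Ascoli theorem and weak lower semicontinuity.
\end{proof}

\begin{fact}[Propagation of smallness]\label{fact:small}
There are $\kappa_0,C>0$, depending on $W$, with the following property. Let $u$ be a bounded solution and $I$ an interval with $\int_I\rho(u)(t_0,x)\,dx=\kappa\le\kappa_0$. Let $I_s$ be obtained by removing a length $|s|$ at each finite end of $I$. Then $\int_{I_s}\rho(u)(t_0+s,x)\,dx\le C\kappa$ as long as $|I_s|\ge1$.
\end{fact}

\begin{proof}
By exhaustion we may assume that $I$ is bounded. On an interval of length at least $1$, $\sup d(u)^2\le2\int\rho(u)\,dx$. As long as this quantity is small, the energy density is comparable to $\rho(u)$, and the outgoing flux $\frac12(u_t\pm u_x)^2+W(u)$ through the moving endpoints is nonnegative. The energy in $I_s$ is then nonincreasing in $|s|$, and a continuity argument concludes.
\end{proof}

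\begin{lemma}\label{lem:cacc}
Let $u$ be a bounded solution. For every real test function $\chi$ of $(t,x)$,
\[
\int\chi^2W'(u)^2\le C\int(\chi^2+|\nabla\chi|^2)\,|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Testing \eqref{eq:main} with $\chi^2W'(u)\in H^1(\R^2)$ gives
\[
\int\chi^2W'(u)^2=\int\chi^2W''(u)(u_t^2-u_x^2)+2\int\chi W'(u)(\chi_tu_t-\chi_xu_x).
\]
The last term is absorbed by Young's inequality.
\end{proof}

\begin{fact}[Solitons]\label{fact:solitons}
There is $\delta_*>0$, smaller than a quarter of the distance between any two vacua, such that every soliton $Q$ has the following properties. The set $\{d(Q)\ge\delta_*\}$ is a compact interval, and $\max d(Q)\ge2\delta_*$. Outside this interval, $Q$ tends strictly monotonically and exponentially to vacua. Call $Q$ \emph{normalized} if the left endpoint of the interval is $0$. Then there are at most $2|\V|$ normalized solitons, and we denote by $l$ a bound for the lengths of their intervals.
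\end{fact}

\begin{proof}
Choose $\delta_*$ so small that $W>0$ on $\{0<d\le2\delta_*\}$. A soliton satisfies $Q'^2=2W(Q)$, and takes no vacuum value, by uniqueness for $Q''=W'(Q)$. So $Q'\ne0$ where $d(Q)\le2\delta_*$. From such a point, $Q$ converges monotonically and exponentially to the nearest vacuum in one direction of $x$, and leaves $\{d<2\delta_*\}$ in the other. For a normalized soliton, $Q(0)$ is one of the $2|\V|$ points with $d=\delta_*$, and it determines $Q'(0)$.
\end{proof}

\begin{fact}[{Bernstein--Bochner \cite[Theorem~4.2.1]{Boc55}}]\label{fact:bernstein}
Let $w$ be continuous on an open quadrant $\{\xi>\xi_0,\ \eta>\eta_0\}$, with $(-\partial_\xi)^j(-\partial_\eta)^kw\ge0$ for all $j,k\ge0$. Then $w=\int e^{-\lambda\xi-\lambda'\eta}\,d\varpi(\lambda,\lambda')$ for a positive measure $\varpi$ on $[0,\infty)^2$. A measure whose Laplace transform converges absolutely on a quadrant is determined by this transform.
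\end{fact}

The inequalities may be understood in the sense of distributions. All derivatives of $w$ are then measures, so that $w$ is smooth.

{\small
\begin{thebibliography}{99}

\bibitem{ALL97} O.~Alvarez, J.-M.~Lasry, P.-L.~Lions, Convex viscosity solutions and state constraints, \emph{J.\ Math.\ Pures Appl.}\ 76 (1997), 265--288.

\bibitem{Bal26} G.~Bal, Scattering theory and uniform-in-time convergence of splitting methods for the Schr\"odinger equation, arXiv preprint, November 2026.

\bibitem{BMW94} B.~Birnir, H.~P.~McKean, A.~Weinstein, The rigidity of sine-Gordon breathers, \emph{Comm.\ Pure Appl.\ Math.}\ 47 (1994), 1043--1051.

\bibitem{Boc55} S.~Bochner, \emph{Harmonic Analysis and the Theory of Probability}, University of California Press, Berkeley, 1955.

\bibitem{BRS17} N.~Burq, G.~Raugel, W.~Schlag, Long time dynamics for damped Klein--Gordon equations, \emph{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.}\ 50 (2017), 1447--1498.

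\bibitem{CLL20} G.~Chen, J.~Liu, B.~Lu, Long-time asymptotics and stability for the sine-Gordon equation, arXiv:2009.04260.

\bibitem{CMY21} R.~C\^ote, Y.~Martel, X.~Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation, \emph{Arch.\ Ration.\ Mech.\ Anal.}\ 239 (2021), 1837--1874.

\bibitem{CM23} S.~Cuccagna, M.~Maeda, Asymptotic stability of kink with internal modes under odd perturbation, \emph{NoDEA} 30 (2023).

\bibitem{Den93} J.~Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation, \emph{Comm.\ Math.\ Phys.}\ 158 (1993), 397--430.

\bibitem{DKM13} T.~Duyckaerts, C.~Kenig, F.~Merle, Classification of radial solutions of the focusing, energy-critical wave equation, \emph{Camb.\ J.\ Math.}\ 1 (2013), 75--144.

\bibitem{Ens78} V.~Enss, Asymptotic completeness for quantum mechanical potential scattering. I, \emph{Comm.\ Math.\ Phys.}\ 61 (1978), 285--291.

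\bibitem{GGSZ} O.~M.~L.~Gomide, M.~Guardia, T.~M.~Seara, C.~Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent.\ Math.}\ (2025), arXiv:2107.14566.

\bibitem{Gra90} G.~M.~Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm.\ Math.\ Phys.}\ 132 (1990), 73--101.

\bibitem{JKL22} J.~Jendrej, M.~Kowalczyk, A.~Lawrie, Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line, \emph{Duke Math.\ J.}\ 171 (2022), 3643--3705.

\bibitem{JL23} J.~Jendrej, A.~Lawrie, Soliton resolution for the energy-critical nonlinear wave equation in the radial case, \emph{Ann.\ PDE} 9 (2023).

\bibitem{KK07} A.~I.~Komech, A.~A.~Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, \emph{Arch.\ Ration.\ Mech.\ Anal.}\ 185 (2007), 105--142.

\bibitem{KK20} A.~I.~Komech, E.~A.~Kopylova, Attractors of nonlinear Hamiltonian partial differential equations, \emph{Russian Math.\ Surveys} 75 (2020), 1--87, arXiv:1907.06998.

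\bibitem{KMV04} A.~I.~Komech, N.~J.~Mauser, A.~P.~Vinogradov, Attraction to solitons in relativistic nonlinear wave equations, \emph{Russ.\ J.\ Math.\ Phys.}\ 11 (2004), 289--307.

\bibitem{KM25} M.~Kowalczyk, Y.~Martel, Asymptotic analysis of small energy breathers for the nonlinear Klein--Gordon equation, arXiv:2511.20553.

\bibitem{KMM17} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, \emph{J.\ Amer.\ Math.\ Soc.}\ 30 (2017), 769--798.

\bibitem{KMMV21} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, H.~Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models, \emph{Ann.\ PDE} 7 (2021).

\bibitem{MM00} Y.~Martel, F.~Merle, A Liouville theorem for the critical generalized Korteweg--de Vries equation, \emph{J.\ Math.\ Pures Appl.}\ 79 (2000), 339--425.

\bibitem{SK87} H.~Segur, M.~D.~Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, \emph{Phys.\ Rev.\ Lett.}\ 58 (1987), 747--750.

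\bibitem{Ser18} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann.\ Inst.\ H.\ Poincar\'e Anal.\ Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem{Sof06} A.~Soffer, Soliton dynamics and scattering, in \emph{International Congress of Mathematicians, Vol.~III}, European Mathematical Society, Z\"urich, 2006, 459--471.

\bibitem{SW99} A.~Soffer, M.~I.~Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent.\ Math.}\ 136 (1999), 9--74.

\bibitem{Tao07} T.~Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn.\ Partial Differ.\ Equ.}\ 4 (2007), 1--53.

\end{thebibliography}
}
\end{document}
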